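\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[M\"obius disjointness and critical cocycles]
{M\"obius disjointness and the invariant measures of critical
one-frequency cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sarnak's conjecture for the projective action of every analytic
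$\SL(2,\R)$ cocycle over an irrational rotation.  The case that remained open
was the critical one, where the Lyapunov exponent vanishes but the cocycle
is not almost reducible.  We show that a critical cocycle is uniquely ergodic.
If it is homotopic to a constant, as for the critical almost Mathieu operator,
its invariant measure is carried by a measurable graph.  No arithmetic
condition is imposed.
\end{abstract}


\maketitle

\section{Introduction}

We answer two questions about analytic $\SL(2,\R)$ cocycles over an irrational
rotation of $\T=\R/\Z$.  One is arithmetic: we show that their projective
dynamics always satisfies Sarnak's conjecture.  The other is ergodic, and was
the obstacle to the first: we find the invariant measures of the cocycles
which lie between the KAM regime, characterized by Avila in \cite{A3}, and
nonuniform hyperbolicity.

\subsection{``The M\"obius function and distal flows''}

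A homeomorphism $T$ of a compact metric space is {\it M\"obius disjoint} if
\[
\lim_{N \to \infty} \frac1N \sum_{n=1}^N \mu(n) F(T^n P)=0
\]
for every continuous $F$ and every point $P$, where $\mu$ is the M\"obius
function.  Sarnak \cite{S} conjectured that this holds whenever $T$ has zero
topological entropy.  In the paper whose title we have borrowed, Liu and Sarnak
\cite{LS} tested the conjecture on the analytic skew products
$(x,w) \mapsto (x+\alpha,w+\phi(x))$ of the two-torus.  They needed a condition
on the Fourier coefficients of $\phi$, which was removed by Wang \cite{W}.
For $\phi$ of non-zero degree see \cite{KL}.

The first non-commutative version of the problem is obtained by letting the
fiber maps be projective.  Given $\alpha \in \R \smallsetminus \Q$ and
$A \in C^\omega(\T,\SL(2,\R))$, let
\begin{equation} \label{T}
T(x,w)=(x+\alpha,A(x) \cdot w), \quad (x,w) \in \T \times \PP,
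\end{equation}
where $\PP=\R \cup \{\infty\}$ is the projective line.  This map has zero
entropy, but its dynamics can be very far from that of a skew rotation, as
Herman showed \cite{H}.  Write $A_k(z)=A(z+(k-1)\alpha) \cdots A(z)$ and, for
small real $y$,
\[
L(y)=\lim_{k \to \infty} \frac1k \int_\T \ln \|A_k(x+iy)\| dx, \quad L=L(0).
\]
By \cite{A1}, $L(y)$ is even, convex and piecewise affine, and its right
derivative at $0$ is $2\pi\omega$ for an integer $\omega \geq 0$, the
{\it acceleration}.  When $L=0$, the cocycle $(\alpha,A)$ is called
{\it subcritical} if $\omega=0$ and {\it critical} if $\omega>0$.
Avila \cite{A2}, \cite{A3} proved that subcritical cocycles are
{\it almost reducible}: they can be conjugated arbitrarily close to a constant,
analytically in a fixed band.

Huang, Wang, Wang and Zhou \cite{HWWZ} proved that (\ref{T}) is M\"obius
disjoint for almost reducible cocycles, and the case $L>0$ is easy.
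Since a typical Schr\"odinger operator has no critical energies \cite{A1},
this covers all energies for typical potentials.  It says nothing about the
spectrum of the critical almost Mathieu operator, nor about cocycles of
non-zero degree with $L=0$ (all of which are critical).  Here we complete the
picture.

\begin{thm} \label{sarnak}
For every $\alpha \in \R \smallsetminus \Q$ and every
$A \in C^\omega(\T,\SL(2,\R))$, the map (\ref{T}) is M\"obius disjoint.
\end{thm}

\subsection{Ergodic theory of critical cocycles}

An {\it invariant graph} is a measurable $g:\T \to \PP$ with
$A(x) \cdot g(x)=g(x+\alpha)$ almost everywhere.  It carries exactly one
invariant probability measure, and with this measure $T$ is isomorphic to the
base rotation.  If $L>0$ there are two ergodic measures, carried by the
Oseledets graphs \cite{H}.  If $L=0$, general theory \cite{Fur}, \cite{T} only
provides a list of alternatives: there may be invariant graphs, or an
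invariant pair of directions, or a measurable conjugacy to a cocycle of
rotations.  The last two produce extensions of the base by cocycles that are
merely measurable, and for those no method gives M\"obius disjointness.

A conjugacy to rotations can be analyzed by the renormalization of
Avila and Krikorian \cite{AK1}, \cite{AK2} provided it is square integrable, but
general theory does not supply any integrability.  As far as we know, it was
not known which alternative holds even for the critical Harper map
\begin{equation} \label{harper}
(x,w) \mapsto (x+\alpha,E-2\cos 2\pi x-1/w),
\end{equation}
with $E$ in the spectrum of the critical almost Mathieu operator.  Its attractor
was investigated, partly numerically, in \cite{PRSS} and \cite{DJKR}.

Let $\deg A$ be the winding number of the first column of $A$ around $0$.

\begin{thm} \label{erg}
Let $(\alpha,A)$ be critical.  Then $T$ is uniquely ergodic, and one of the
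following holds.
\begin{enumerate}
\item The invariant measure is carried by an invariant graph.
\item $|\deg A| \geq \omega$, the cocycle is measurably conjugate to a cocycle
of rotations, and the invariant measure is equivalent to Lebesgue measure.
\end{enumerate}
In particular, (1) holds whenever $A$ is homotopic to a constant.
\end{thm}

This applies to (\ref{harper}), where $\deg A=0$, $L=0$ and $\omega=1$
\cite{A1}.  The graph is then discontinuous for all but countably many $E$, since
a continuous invariant graph makes the fibered rotation number rationally
dependent on $\alpha$.  Read backwards, the theorem is a rigidity statement.

\begin{cor}
Let $A$ be homotopic to a constant, with $L=0$.  If $T$ has an invariant
probability measure which is not carried by a graph, then $(\alpha,A)$ is almost
reducible.
\end{cor}

\begin{proof}
By Theorem \ref{erg} the cocycle is subcritical, so \cite{A3} applies.
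\end{proof}

Although there is no exponential contraction, the graph behaves as an attractor.
It is also the limit of the unstable directions of complex perturbations,
whether these are obtained by complexifying the energy or, as in \cite{A3}, by
composing with an imaginary rotation.  Below $\HH$ is the upper half plane.

\begin{cor}
In case (1) of Theorem \ref{erg}, let $g$ be the invariant graph.  Then
\[
\frac1N \sum_{k<N} \dist(A_k(x) \cdot w,A_k(x) \cdot w') \to 0
\]
uniformly in $x \in \T$ and $w,w' \in \PP$.  If continuous cocycles
$A^{(j)}:\T \to \SL(2,\C)$ converge uniformly to $A$ and have invariant sections
$g_j:\T \to \HH$, then $g_j \to g$ in measure.
\end{cor}

\begin{proof}
An invariant measure for the action on triples $(x,w,w')$ is carried by
$\{w=w'=g(x)\}$, which gives the first claim.  A weak limit $\hat \nu$ of the
measures on the graphs of $g_j$ is invariant for the action of $(\alpha,A)$ on
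$\T \times \overline \HH$.  Replacing each point of $\HH$ by its harmonic measure
on $\PP$, we get a $T$-invariant measure, which must be carried by $g$.  Harmonic
measure has no atoms, so $\hat \nu$ itself is carried by $g$.  The second claim
follows by Lusin's theorem.
\end{proof}

\begin{rem}
The logarithmically averaged form of Sarnak's conjecture is known for all zero
entropy systems with countably many ergodic measures \cite{FH}.
Theorem \ref{sarnak} concerns ordinary averages.  We obtain no rate of
convergence, and we do not treat the action on oriented directions, which
double covers (\ref{T}).
\end{rem}

\section{How the argument works}

This section is informal, and nothing that follows depends on it.

Part of our scheme resembles the angle estimate of \cite{A3}.  There, the vanishing of
the Lyapunov exponent is first turned into a finite scale bound, by means of
\cite{BJ}.  Then a subharmonic quantity which is under control on a small set is
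carried around the circle by the dynamics, and harmonic measure fills in the
gaps.  All this takes place in a band where $L(y)=0$, and a critical cocycle has
no such band.  But if $q$ is a continued fraction denominator of $\alpha$ and we
iterate only $O(q)$ times, the acceleration costs just a bounded factor in the
band of width $1/q$.  We work in that band.  The price is that all
errors must be kept bounded, so the finite scale bound has to be proved anew.

Think of $k \mapsto A_k(x)^{-1} \cdot i$ as a path in the hyperbolic plane.  In
section \ref{growthsec} we show that if $L=0$, the largest diameter (over all $x$)
of the first $7q$ steps exceeds that of the first $2q$ steps by a bounded amount.
The tool is the four point inequality of hyperbolic geometry, which also lies
behind the avalanche principle of \cite{GS}.  Harmonic measure and the
equidistribution of $q$ iterates spread this information from the extremal $x$ to
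most $x$.  It follows that at the times of close return the path stays at a
nearly constant distance from a center, so it cannot be running fast
along a geodesic.

In section \ref{rescsec} we suppose that there is an invariant pair or a conjugacy
to rotations, and we magnify by a factor $q$ around a density point of the
conjugacy, as in \cite{AK1}, \cite{AK2}.  Subharmonicity takes the place of square
integrability in giving complex bounds.  An invariant pair is an invariant geodesic,
and the previous step is what prevents the iterates from blowing up.  The limits are
entire functions of slow growth with values in a one-parameter group, so they are
exponentials.  They grow in the imaginary direction only as much as the degree forces
them to, and this bounds the acceleration.

Thus a critical cocycle either has a unique invariant graph, in which case its
complexity is bounded, or it looks at small scales like a skew rotation of non-zero
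degree.  In the second case distinct prime powers of $T$ are almost uncorrelated, as in
\cite{KL}, \cite{ALR}.  This is shown in section \ref{degsec}.

\section{Ingredients}

We fix $\alpha$ and $A$, and choose $0<h<1/2$ and $\Gamma>0$ such that $A$ is
holomorphic near the band $|\Im z| \leq h$, with $\ln \|A\| \leq \Gamma$ there.  Matrix
norms are operator norms, and $C$ denotes constants depending only on $h$ and $\Gamma$.
The functions
\[
u_k(z)=\ln \|A_k(z)\|
\]
are continuous and subharmonic in the band, and $0 \leq u_k \leq \Gamma k$.  We write
$e(w)=e^{2\pi i w}$ and let $R_\phi$ be the rotation by the angle $2\pi\phi$.  For
complex $\phi$ we have $\ln \|R_\phi\|=2\pi|\Im \phi|$.

Let $p_n/q_n$ be the convergents of $\alpha$, and let $\|\cdot\|_\T$ be the distance
to $\Z$.  Recall that $1/(2q_{n+1})<|q_n\alpha-p_n|<1/q_{n+1}$, that
$q_{n+2} \geq 2q_n$, and that the arcs of radius $1/q_n$ around any $q_n$ consecutive
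points of an orbit cover $\T$.

A sequence of functions $f_n$ on $\T$ is {\it bounded in measure} if
$\sup_n |\{|f_n|>K\}| \to 0$ as $K \to \infty$.

\subsection{Criteria for disjointness}

We quote three results.  The first is the combination of \cite[Theorem 1]{A3} and
\cite[Theorem 1.2]{HWWZ}.

\begin{thm} \label{sub}
If $(\alpha,A)$ is subcritical, then it is almost reducible, and $T$ is M\"obius
disjoint.
\end{thm}

The second is due to Huang, Wang and Ye \cite{HWY}.  For an invariant probability
measure $\nu$, let $S_N(\nu,\epsilon)$ be the least number of $\epsilon$-balls of the
metric $\frac1N \sum_{k<N} \dist(T^kP,T^kP')$ whose union has measure greater than
$1-\epsilon$.

\begin{thm} \label{hwy}
If $\liminf_N N^{-\tau} S_N(\nu,\epsilon)=0$ for all $\tau,\epsilon>0$ and every
invariant probability measure $\nu$, then $T$ is M\"obius disjoint.
\end{thm}

The third is the criterion of K\'atai \cite{K} and Bourgain, Sarnak and Ziegler
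\cite{BSZ}, in the form given in \cite{ALR}.

\begin{thm} \label{kbsz}
Let $a_n$ be a bounded sequence.  If
$\limsup_N |\frac1N \sum_{n \leq N} a_{rn} \overline{a_{sn}}|$ tends to $0$ as the
distinct primes $r,s$ tend to infinity, then
$\frac1N \sum_{n \leq N} \mu(n) a_n \to 0$.
\end{thm}

\subsection{Invariant measures}

Both lemmas of this subsection are standard.

\begin{lemma} \label{graphs}
If $T$ has finitely many ergodic measures, each carried by an invariant graph, then $T$
is M\"obius disjoint.
\end{lemma}

\begin{proof}
Normalize the diameter of $\T \times \PP$ to be $1$.  Let $g$ be an invariant graph and
$\epsilon>0$.  By Lusin's theorem there are $X \subset \T$ with $|X|>1-\epsilon^2$ and
$\delta>0$ such that the points of the graph over $x,x' \in X$ are $\epsilon$-close if
$\|x-x'\|_\T<\delta$.  For each $N$, the set of $x$ with $x+k\alpha \notin X$ for at most
$\epsilon N$ values of $0 \leq k<N$ has measure greater than $1-\epsilon$.  Over two
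$\delta$-close points of this set, the graph has points at mean distance at most
$3\epsilon$.  So $S_N(\nu,4\epsilon)$ is bounded in $N$ for every invariant $\nu$, and
Theorem \ref{hwy} applies.
\end{proof}

We call $(\alpha,A)$ {\it elliptic} if there is a measurable $B:\T \to \SL(2,\R)$ such
that
\begin{equation} \label{N}
N(x)=B(x+\alpha)A(x)B(x)^{-1}
\end{equation}
belongs to $\SO(2,\R)$ almost everywhere.  We call it {\it monomial} if $B$ can be chosen
so that almost every $N(x)$ is diagonal or antidiagonal.

\begin{lemma} \label{tri}
If $(\alpha,A)$ is neither elliptic nor monomial, then $T$ is uniquely ergodic and its
invariant measure is carried by an invariant graph.
\end{lemma}

\begin{proof}
Let $\nu$ be ergodic.  It projects to Lebesgue measure, and its fiber measures satisfy
$A(x)_*\nu_x=\nu_{x+\alpha}$.  The largest mass $a$ of an atom of $\nu_x$ is almost
everywhere constant.  If $a<1/2$, the conformal barycenter \cite{DE} of $\nu_x$ is an
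invariant section $\T \to \HH$.  Sending it to $i$, we see that the cocycle is elliptic.
If $a \geq 1/2$, the atoms of mass $a$ have full measure by ergodicity, so $a=1/2$ or
$a=1$.  If $a=1/2$, we send the two atoms to $\{0,\infty\}$ and see that the cocycle is
monomial.  So every ergodic measure is carried by a graph.  Two distinct invariant graphs
differ almost everywhere, and would again make the cocycle monomial.
\end{proof}

\subsection{Subharmonic functions}

In the next two lemmas, $v$ is a continuous function on
$\{z \in \C/\Z,\ |\Im z| \leq h\}$ which is subharmonic in the interior, with
$0 \leq v \leq H$, and $0<r \leq h/2$.  The first one plays the role of the Brownian motion
argument of \cite{A3}.

\begin{lemma} \label{harm}
If the maximum of $v$ over $\T$ is attained at $x_*$, then
\[
\int_{x_*-r}^{x_*+r} (v(x_*)-v(x)) dx \leq C H r^2.
\]
\end{lemma}

\begin{proof}
By the maximum principle, $f(z)=v(x_*)+H|\Im z|/h-v(z)$ is non-negative.  Since $v$ is
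subharmonic, the mean of $f$ over the disk $|z-x_*| \leq r$ is at most $Hr/h$.  So this disk
contains a point $z_1$ with $|\Im z_1| \geq r/2$ and $f(z_1) \leq CHr$.  Consider the upper
or lower half of the disk $|z-x_*|<2r$, whichever contains $z_1$.  There $f$ is
superharmonic, and the harmonic measure seen from $z_1$ has density at least $1/(Cr)$ on
$[x_*-r,x_*+r]$.  Hence the integral of $f$ over this segment is at most $Crf(z_1)$.
\end{proof}

The second is a form of Kolmogorov's inequality for conjugate functions.

\begin{lemma} \label{osc}
We have
\[
\int_\T \Big( \sup_{|z-x| \leq r} v(z)-v(x) \Big)^{1/2} dx \leq C (Hr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\tau=4H/h$.  Replace $v$ by $\max\{v,\tau(|\Im z|-h/2)\}$, and extend it by
$\tau(|\Im z|-h/2)$ outside the band.  This does not change $v$ on $|\Im z| \leq h/2$, and
makes it subharmonic on $\C/\Z$, with a compactly supported Riesz measure $\lambda$ of mass
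$\tau/\pi$.  A bounded harmonic function on $\C/\Z$ is constant, so
$v(z)=\int \ln|2\sin\pi(z-a)| d\lambda(a)+\mathrm{const}$.

Let $W$ be given by the same formula, with $a$ replaced by $a^-=\Re a-i|\Im a|$.  Then $W=v$ on
$\T$, and for $y=\Im z \geq 0$ we have $W \geq v$, with $W$ increasing in $y$.  By Jensen's
formula,
\[
\int_\T (W(x+ir)-v(x)) dx=\tau r.
\]
For $y>0$ the function $F=\partial_y W+i\partial_x W=i\pi \int \cot \pi(z-a^-) d\lambda(a)$ is
holomorphic, has positive real part, and tends to $\tau$ as $y \to \infty$.  Therefore
\[
\int_\T |F(x+ir)|^{1/2} dx \leq \sqrt 2\, \Re \int_\T F(x+ir)^{1/2} dx=(2\tau)^{1/2}.
\]
By the Schwarz--Pick lemma, $|F(x'+ir)| \leq C|F(x+ir)|$ if $|x'-x| \leq r$.  So for
$|z-x| \leq r$ and $\Im z \geq 0$,
\[
v(z)-v(x) \leq W(\Re z+ir)-v(x) \leq W(x+ir)-v(x)+Cr|F(x+ir)|.
\]
Take square roots and integrate.  The lower half of the disk is treated in the same way.
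\end{proof}

In particular, if $H=O(q_n)$ and $\|\delta\|_\T=O(1/q_n)$, then $v(\cdot+\delta)-v$ is bounded in
measure as $n \to \infty$.  (For the lower bound, exchange the roles of $x$ and $x+\delta$.)

\subsection{The four point inequality}

For $x \in \T$ and integers $a,b \geq 0$, let
\[
d(a,b)=d_x(a,b)=\ln \|A_b(x)A_a(x)^{-1}\|.
\]
This is symmetric in $a$ and $b$, and equals $u_{b-a}(x+a\alpha)$ if $a \leq b$.  For any four
indices,
\begin{equation} \label{four}
d(a,a')+d(b,b') \leq \max\{d(a,b)+d(a',b'),\ d(a,b')+d(a',b)\}+\ln 2.
\end{equation}
Indeed $e^{d(a,b)}$ is the maximum of $|\det(\xi A_a(x),\xi' A_b(x))|$ over unit row vectors
$\xi,\xi'$.  Choose four vectors realizing the left side of (\ref{four}), and apply the Pl\"ucker
relation
\[
\det(X,X')\det(Y,Y')=\det(X,Y)\det(X',Y')-\det(X,Y')\det(X',Y).
\]

\section{Growth estimate} \label{growthsec}

Here we assume that $L=0$, and we let $q=q_n \geq 4/h$.  Write
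\[
M_k=\max_{x \in \T} u_k(x), \quad M=\max_{k \leq 2q} M_k.
\]
The rotation is uniquely ergodic, so $M_k=o(k)$ \cite{Fu}.  We need a finite scale version of this
fact.

\begin{lemma} \label{growth}
For every $k \geq 1$ we have $M_k \leq M+C(1+k/q)$.
\end{lemma}

\begin{proof}
We first show that $M_k$ is almost convex.  Let $0<\ell<k$ satisfy $\|\ell\alpha\|_\T \leq h/4$.
Apply Lemma \ref{harm} to $u_k$ with $r=2\|\ell\alpha\|_\T$.  Averaging over $|x-x_*| \leq r/2$, we find
$x \in \T$ with
\[
u_k(x)+u_k(x+\ell\alpha) \geq 2M_k-Ck\|\ell\alpha\|_\T.
\]
The left side is $d_x(0,k)+d_x(\ell,k+\ell)$, so (\ref{four}) gives
\begin{equation} \label{conv}
2M_k \leq \max\{2M_\ell,\ M_{k+\ell}+M_{k-\ell}\}+C(1+k\|\ell\alpha\|_\T).
\end{equation}

Next we compare $M_k$ with a concave function.  For $\epsilon>0$ and a large constant $C_1$, let
\[
\Psi(t)=\epsilon t+C_1\Big(\sqrt{t/q}+\sum_{j \geq n} \psi_j(t)\Big), \quad
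\psi_j(t)=\int_0^t \frac{\max\{3q_{j+1}-s,0\}}{q_jq_{j+1}} ds.
\]
Each summand is concave and non-decreasing.  Since $\psi_j(t) \leq 3t/q_j$ and
$\sum_{j \geq n} 1/q_j \leq 4/q$, we have $0 \leq \Psi(t) \leq \epsilon t+C_1(1+13t/q)$.  As $M_k=o(k)$,
the sequence $M_k-\Psi(k)$, $k \geq 1$, attains its maximum at some $k$.  It is enough to show that $k<2q$,
for then we can let $\epsilon \to 0$.

Suppose that $k \geq 2q$.  Take $j \geq n$ with $q_j \leq k/2<q_{j+1}$, and let $\ell$ be the largest multiple
of $q_j$ not exceeding $k/2$.  Then
\[
k/4<\ell \leq k/2, \quad k+\ell<3q_{j+1}, \quad
\|\ell\alpha\|_\T \leq \frac{\ell}{q_jq_{j+1}}<\frac1q \leq \frac h4.
\]
Let $\Delta=2\Psi(k)-\Psi(k+\ell)-\Psi(k-\ell)$.  Keeping only the contributions of the square root and of
$\psi_j$, we get
\[
\Delta \geq C_1\Big(\frac1{64}+\frac{\ell^2}{q_jq_{j+1}}\Big) \geq \frac{C_1}{64}(1+k\|\ell\alpha\|_\T).
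\]
By maximality, $M_{k+\ell}+M_{k-\ell} \leq 2M_k-\Delta$.  Since $\Psi$ is increasing and $\ell \leq k-\ell$, we
have $\Psi(k)-\Psi(\ell) \geq \Psi(k)-\Psi(k-\ell) \geq \Delta$, so maximality also gives
$M_\ell \leq M_k-\Delta$.  This contradicts (\ref{conv}) if $C_1$ is large enough.
\end{proof}

The lemma only speaks about the worst phase.  We now derive a statement about most phases.

\begin{prop} \label{dk}
Let $m=m(n)$ satisfy $0<m \leq 2q_n$ and $\|m\alpha\|_\T \leq 2/q_n$.  Then the positive part of $u_{2m}-u_m$ is
bounded in measure as $n \to \infty$.
\end{prop}

\begin{proof}
For a finite set $V$ of indices, let $D_V(x)=\max_{a,b \in V} d_x(a,b)$.  Let $W=\{0,\dots,7q\}$ and, for
$a \in \{0,m,2m\}$, let $V_a=\{a,\dots,a+3q\} \subset W$.  By Lemma \ref{growth}, $D_W \leq M+C$ on $\T$.

Choose $k \leq 2q$ and $x_*$ with $u_k(x_*)=M$, and let $I$ be the arc of radius $1/q$ around $x_*$.  The arcs
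$I-j\alpha$, $0 \leq j<q$, cover $\T$, and on $I-j\alpha$ we have
$D_{V_0}(x) \geq d_x(j,j+k)=u_k(x+j\alpha)$.  So by Lemma \ref{harm},
\[
\int_\T \max\{M-D_{V_0},0\} dx \leq q \int_I (M-u_k) dx \leq C.
\]
Since $D_{V_a}(x)=D_{V_0}(x+a\alpha)$, it follows that
\begin{equation} \label{diam}
\int_\T (D_W-D_{V_a}) dx \leq C.
\end{equation}

Let $\rho=\max_{0 \leq j \leq 3q} u_j$ and $\rho_a(x)=\max_{j \in W} d_x(a,j)$.  Note that
$\rho(x+a\alpha)=\max_{j \in V_a} d_x(a,j)$.  Apply (\ref{four}) to a pair $(a,j)$ realizing $\rho_a(x)$ and a pair
realizing $D_{V_a}(x)$.  This gives
\[
0 \leq \rho_a(x)-\rho(x+a\alpha) \leq D_W(x)-D_{V_a}(x)+\ln 2.
\]
The function $\rho$ is subharmonic with $0 \leq \rho \leq 3\Gamma q$, and $\|a\alpha\|_\T \leq 4/q$.  So
(\ref{diam}) and Lemma \ref{osc} show that $\rho_a-\rho$ is bounded in measure for each of the three values of $a$.

Finally, apply (\ref{four}) to the pair $(0,2m)$ and a pair $(m,j)$ realizing $\rho_m(x)$.  We get
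\[
u_{2m}(x)+\rho_m(x) \leq \max\{u_m(x),u_m(x+m\alpha)\}+\max\{\rho_0(x),\rho_{2m}(x)\}+\ln 2.
\]
By Lemma \ref{osc}, $u_m(\cdot+m\alpha)-u_m$ is also bounded in measure, and the result follows.
\end{proof}

\section{Rescaling} \label{rescsec}

We now assume that $L=0$ and that the cocycle is elliptic or monomial.  Let $B$ be as in (\ref{N}), and let
$N_k(x)=B(x+k\alpha)A_k(x)B(x)^{-1}$.  Our goal is the following.

\begin{thm} \label{acc}
In the monomial case $\omega=0$.  In the elliptic case $\omega \leq |\deg A|$.
\end{thm}

We let $n$ tend to infinity through even integers and mostly drop it from the notation, writing
\[
q=q_n, \quad q'=q_{n-1}, \quad m=2q, \quad m'=2q', \quad
\delta=m\alpha-2p_n, \quad \delta'=m'\alpha-2p_{n-1}.
\]
Then $\delta'<0<\delta$ and
\begin{equation} \label{area}
m'\delta-m\delta'=2p_{n-1}m-2p_nm'=4.
\end{equation}
After passing to a subsequence, $q\delta \to \eta \in [0,2]$ and $q\delta' \to \eta' \in [-2,-1]$.

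\begin{lemma} \label{limits}
For every $\epsilon>0$ there are sets $G_n \subset \T$, of measure greater than $1-\epsilon$ for large $n$, with the
following property.  Every sequence $x_n \in G_n$ has a subsequence along which $B(x_n)$ converges to some
$B_* \in \SL(2,\R)$ and, for each of the four choices $k=q,q',m,m'$,
\[
\frac{B_*A_k(x_n+t/q)B_*^{-1}}{\|A_k(x_n)\|} \to \Phi_k(t)
\]
locally uniformly in $t \in \C$.  The entire function $\Phi_k$ satisfies $\Phi_k(0) \neq 0$ and
$\ln \|\Phi_k(t)\| \leq K(1+|t|)^{3/2}$ for some $K$.  Moreover $N_k(x_n+t/q)/\|A_k(x_n)\| \to \Phi_k(t)$ in measure on
bounded real intervals.
\end{lemma}

\begin{proof}
By Lemma \ref{osc}, the function
\[
\sum_{1 \leq 2^j \leq hq/2} 2^{-3j/4} \Big(\sup_{|t| \leq 2^j} u_k(x+t/q)-u_k(x)\Big)^{1/2}
\]
has integral at most $C$.  So if $K$ is large, then outside a set of $x$ of measure $\epsilon/2$ we have
$\|B(x)\| \leq K$ and, for all four choices of $k$,
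\[
u_k(x+t/q) \leq u_k(x)+K(1+|t|)^{3/2}, \quad t \in \C,\ |t| \leq hq/4.
\]
Translations are continuous in measure, so
\[
\beta_n(x)=\int_\R \min\{1,\|B(x+t/q)-B(x)\|\} e^{-|t|} dt
\]
tends to $0$ in $L^1(\T)$.  We define $G_n$ by requiring in addition that
$\beta_n(x) \leq \|\beta_n\|_{L^1}^{1/2}$.  The existence of the limits follows from Montel's theorem.  The last claim
holds because $B(x_n+t/q) \to B_*$ in measure on bounded intervals and $\|k\alpha\|_\T \leq 2/q$.
\end{proof}

\begin{lemma} \label{bounded}
The functions $u_m$ and $u_{m'}$ are bounded in measure.
\end{lemma}

\begin{proof}
In the elliptic case $u_k(x) \leq \ln\|B(x)\|+\ln\|B(x+k\alpha)\|$, and there is nothing to prove.  Consider the monomial
case.  We treat $m$; for $m'$, replace $q$ by $q'$ in the subscripts and $\eta$ by $\eta'$.

If the claim fails, then along a subsequence $u_m$ tends to infinity on sets of measure bounded below.  By Proposition
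\ref{dk} and Lemma \ref{osc}, for small $\epsilon$ and large $K$ we can choose $x_n \in G_n$ with
\begin{equation} \label{choice}
u_m(x_n) \to \infty, \quad u_{2m}(x_n) \leq u_m(x_n)+K, \quad u_m(x_n+m\alpha) \geq u_m(x_n)-K.
\end{equation}
Pass to the limit as in Lemma \ref{limits}.  For almost every real $t$, the matrix $\Phi_q(t)$ is diagonal or
antidiagonal.  By analyticity it has the same type for all $t$, and it vanishes only on a discrete set.  Hence, in any
bounded interval, the set of $t$ for which $N_q(x_n+t/q)$ has the other type has measure tending to $0$.  A product of two
matrices of the same type is diagonal, and $N_m=N_q(\cdot+q\alpha)N_q$.  So $\Phi_m$ is diagonal.

By the first condition in (\ref{choice}), $\det \Phi_m=0$, so one of the two diagonal entries vanishes identically.  By the
third, $\Phi_m(\eta) \neq 0$.  Since also $\Phi_m(0) \neq 0$, the product $\Phi_m(\eta)\Phi_m(0)$ is not zero.  This product
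is the limit of $B_*A_{2m}(x_n)B_*^{-1}/\|A_m(x_n)\|^2$, so $u_{2m}(x_n) \geq 2u_m(x_n)-O(1)$.  This contradicts
(\ref{choice}).
\end{proof}

From now on we take $G_n$ of measure greater than $3/4$, and we arrange that $u_m$ and $u_{m'}$ are uniformly bounded on
$G_n$.  There is then no need to normalize.  For any $x_n \in G_n$ we have, along a subsequence,
\[
B_*A_m(x_n+t/q)B_*^{-1} \to \Phi(t), \quad B_*A_{m'}(x_n+t/q)B_*^{-1} \to \Phi'(t),
\]
where $\Phi$ and $\Phi'$ are entire functions with values in $\SL(2,\C)$ (the prime is not a derivative).

\begin{lemma} \label{model}
In the monomial case $\Phi(t)=\Phi(0)\diag(e^{ct},e^{-ct})$ and $\Phi'(t)=\Phi'(0)\diag(e^{c't},e^{-c't})$, with $c,c'$ real.
In the elliptic case $\Phi(t)=R_{a+ct}$ and $\Phi'(t)=R_{a'+c't}$, with $a,a',c,c'$ real, and
\begin{equation} \label{degree}
c'\eta-c\eta'=4\deg A.
\end{equation}
\end{lemma}

\begin{proof}
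For real $t$, the matrix $\Phi(t)$ lies in the closed group in which $N$ takes its values.  By connectedness and analytic
continuation, $\Phi(0)^{-1}\Phi(t)$ is $\diag(e^{\phi(t)},e^{-\phi(t)})$ in the monomial case and $R_{\phi(t)}$ in the elliptic
case.  Here $\phi$ is entire, real on $\R$, and vanishes at $0$.  The growth bound of Lemma \ref{limits} shows that
$\Re \phi$, respectively $\Im \phi$, is $O(1+|t|^{3/2})$.  By the Borel--Carath\'eodory inequality, $\phi$ is linear.  The same
applies to $\Phi'$.

To prove (\ref{degree}), lift $A$ to a map $\tilde A$ from $\R$ to the universal cover of $\SL(2,\R)$, and let $\zeta$ be the
central element given by a full turn.  Then $\tilde A_k(x+1)=\zeta^{k \deg A}\tilde A_k(x)$.  Writing $\tilde A_{m+m'}$ as a product
in two ways and using (\ref{area}), we get
\[
\tilde A_{m'}(x+\delta)\tilde A_m(x)=\zeta^{4\deg A}\tilde A_m(x+\delta')\tilde A_{m'}(x).
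\]
This identity is not affected if we multiply $\tilde A_m$ and $\tilde A_{m'}$ by powers of $\zeta$, or conjugate both by a lift of
$B_*$.  So we may assume that after rescaling they converge to the lifted rotations by $a+ct$ and $a'+c't$.  At $x=x_n$ the identity
becomes in the limit $a'+c'\eta+a=4\deg A+a+c\eta'+a'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{acc}]
We estimate $L(y)$ using only the iterates which start and end near $x_n$.  Let $J=[x_n+\delta',x_n+\delta)$.  Put $\tau(x)=m$ on
$[x_n+\delta',x_n)$ and $\tau(x)=m'$ on $[x_n,x_n+\delta)$, and let $f(x)=x+\tau(x)\alpha$.  Then $f$ exchanges the two subintervals,
so it is an irrational rotation of $J$.  By (\ref{area}), $\int_J \tau dx=4$.

Let $Z:\C \to \SL(2,\C)$ be entire and let $Z_n(z)=Z(q(z-x_n))B_*$.  For $|y| \leq h$ we have $u_k(x+iy)/k \to L(y)$ for almost every
$x$.  Take this limit along the times given by the iterates of $f$.  Submultiplicativity and the ergodic theorem for $f$ yield
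\[
4L(y) \leq \int_J \ln \|Z_n(f(x)+iy)A_{\tau(x)}(x+iy)Z_n(x+iy)^{-1}\| dx.
\]
By convexity, $L(y) \geq 2\pi\omega y$ for $y>0$.  Set $y=Y/q$ with $Y>0$ fixed, multiply by $q$, and let $n \to \infty$.  With
$z=t+iY$, we obtain
\begin{equation} \label{kac}
8\pi\omega Y \leq \int_{\eta'}^0 \ln \|Z(z+\eta)\Phi(z)Z(z)^{-1}\| dt+
\int_0^{\eta} \ln \|Z(z+\eta')\Phi'(z)Z(z)^{-1}\| dt.
\end{equation}

In the monomial case, take $Z$ to be the identity.  Since $c$ and $c'$ are real, the right side of (\ref{kac}) is bounded independently of
$Y$.  So $\omega=0$.

In the elliptic case, take $Z(z)=R_{bz^2}$ with $b=-c'/(2\eta')$.  The second integrand vanishes, and the first equals
$2\pi|c-c'\eta/\eta'|Y$.  By (\ref{degree}), the right side of (\ref{kac}) is $8\pi|\deg A|Y$.
\end{proof}

\section{Non-zero degree} \label{degsec}

In this section the cocycle is elliptic, with $L=0$ and $\deg A \neq 0$.  Write $N_k=R_{\phi_k}$, with $\phi_k:\T \to \R/\Z$ measurable.
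Change coordinates in the fibers by $B$, and identify $\PP$ with $\R/\Z$ by sending $w \in \R/\Z$ to the line through the first column of
$R_{w/2}$.  Then
\[
T^k(x,w)=(x+k\alpha,w+2\phi_k(x)).
\]
This change of coordinates is defined almost everywhere for any measure which projects to Lebesgue measure on the base.  Let $\nu$ be Lebesgue
measure in the new coordinates.  It is invariant, and equivalent to Lebesgue measure in the old ones.

Let $r,s \geq 1$ be coprime, and let $\kappa$ be an ergodic probability measure for $T^r \times T^s$, acting on pairs $((x,w),(x',w'))$.  Its
projection to $(x,x')$ is ergodic for the translation by $(r\alpha,s\alpha)$.  It is therefore the image of Lebesgue measure under an embedding
\[
\sigma \mapsto (x_0+r\sigma,x_0'+s\sigma), \quad \sigma \in \T,
\]
and the dynamics acts by $\sigma \mapsto \sigma+\alpha$.

\begin{lemma} \label{join}
If $k,k' \in \Z$ and $kr^2 \neq k's^2$, then the conditional expectation $E(\sigma)$ of $e(kw-k'w')$ given $\sigma$ vanishes almost everywhere.
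\end{lemma}

\begin{proof}
By the invariance of $\kappa$, we have $E(\sigma+j\alpha)=e(\xi_j(\sigma))E(\sigma)$ for $j \geq 1$, where
\[
\xi_j(\sigma)=2k\phi_{rj}(x_0+r\sigma)-2k'\phi_{sj}(x_0'+s\sigma).
\]
So $|E|$ is constant.  Suppose that it is not zero.  Since $m\alpha$ and $m'\alpha$ tend to $0$ in $\T$, both $e(\xi_m)$ and $e(\xi_{m'})$ tend to $1$ in
measure.  The sets $G_n$ have measure greater than $3/4$.  Arguing as for $\beta_n$ in Lemma \ref{limits}, we can thus choose $\sigma_n$ such that
\[
x_n=x_0+r\sigma_n \in G_n, \quad x_n'=x_0'+s\sigma_n \in G_n,
\]
and such that $e(\xi_m(\sigma_n+t/q))$ and $e(\xi_{m'}(\sigma_n+t/q))$ tend to $1$ in measure on bounded intervals.

Pass to a subsequence along which Lemma \ref{model} applies to both $x_n$ and $x_n'$, and call the slopes $(c_1,c_1')$ and $(c_2,c_2')$.  By the last claim of
Lemma \ref{limits}, $\phi_m(x_n+t/q)$ converges in measure to $c_1t$ plus a constant.  Hence
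\[
\phi_{rm}(x_n+rt/q)=\sum_{j=0}^{r-1} \phi_m(x_n+rt/q+j\delta) \to r^2c_1t+\mathrm{const}.
\]
The same computation at $x_n'$ shows that $\xi_m(\sigma_n+t/q)$ tends to $2(kr^2c_1-k's^2c_2)t$ plus a constant, modulo $1$.  So $kr^2c_1=k's^2c_2$.  Using $m'$
instead of $m$, we get $kr^2c_1'=k's^2c_2'$.  Both pairs of slopes satisfy (\ref{degree}), so $(kr^2-k's^2)\deg A=0$, a contradiction.
\end{proof}

\begin{prop} \label{nonzero}
The measure $\nu$ is the only invariant probability measure of $T$, and $T$ is M\"obius disjoint.
\end{prop}

\begin{proof}
Lemma \ref{join} with $k'=0$ or $k=0$ shows that both marginals of $\kappa$ are equal to $\nu$.  Taking $r=s=1$ and placing an ergodic measure of $T$ on the
diagonal, we get the first claim.

Let $F$ be continuous on $\T \times \PP$.  By the prime number theorem we may assume that $\int F d\nu=0$.  In the new coordinates, expand
$F(x,w)=\sum_k F_k(x)e(kw)$ in $L^2(\nu)$.  Let $r \neq s$ be primes and let $\kappa$ be as above.  Since its marginals are $\nu$, we may integrate
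$F \otimes \overline F$ term by term.  By Lemma \ref{join}, only the pairs of indices $(js^2,jr^2)$, $j \in \Z$, contribute.  The term with $j=0$ is
$\int F_0(x_0+r\sigma)\overline{F_0(x_0'+s\sigma)} d\sigma$, and $\hat F_0(0)=0$.  So
\[
\Big|\int F \otimes \overline F d\kappa\Big| \leq
\sum_{j \neq 0} \|F_{js^2}\|_{L^2}\|F_{jr^2}\|_{L^2}+\sum_{j \neq 0} |\hat F_0(js)|\,|\hat F_0(jr)|.
\]
The right side does not depend on $\kappa$, and by the Cauchy--Schwarz inequality it tends to $0$ as $\min\{r,s\} \to \infty$.  By ergodic decomposition, the same
bound holds for every invariant probability measure of $T^r \times T^s$.  It therefore holds for every limit point of
$\frac1N \sum_{n \leq N} F(T^{rn}P)\overline{F(T^{sn}P)}$, whatever the point $P$.  Theorem \ref{kbsz} now applies to $a_n=F(T^nP)$.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem \ref{erg}]
Since $L=0$ and $\omega>0$, Theorem \ref{acc} shows that the cocycle is not monomial.  If it is not elliptic either, Lemma \ref{tri} gives unique ergodicity
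and (1).  If it is elliptic, Theorem \ref{acc} gives $|\deg A| \geq \omega>0$, and Proposition \ref{nonzero} gives unique ergodicity and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sarnak}]
If $L>0$, the ergodic measures are carried by the two Oseledets graphs, and Lemma \ref{graphs} applies.  The subcritical case is Theorem \ref{sub}.  In the
critical case, we use Lemma \ref{graphs} if alternative (1) of Theorem \ref{erg} holds, and Proposition \ref{nonzero} if alternative (2) holds.
\end{proof}

\end{document}
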